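\documentclass[reqno]{amsart}
\usepackage[round]{natbib}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}_0}
\newcommand{\oo}{\mathbf{0}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Nonfixation at the Critical Density]{Nonfixation for Activated Random
Walks at the Critical Density in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the activated random walk (ARW) model does not fixate at its
critical density $\mu_c$. This holds on $\Z^d$ for every $d$ and on every
infinite transitive graph, for every sleep rate $\lambda$ and every
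nonconstant iid initial occupation. On $\Z^d$ with finite $\lambda$, an
ergodic occupation suffices. At density $\mu<\mu_c$, the probability that a
given vertex is never visited is at most $(1+1/\lambda)(\mu_c-\mu)$. The
proof rests on a new comparison, valid for a general Markov kernel: particles
added to an ARW are dominated by an internal aggregation process which
settles on the vertices that the original particles never visit. The same
comparison shows that redirecting an edge to the sink stochastically
decreases the number of sleeping particles, which answers a question of
Forien.
\end{abstract}

\keywords{Activated Random Walk, nonfixation, critical density}
\subjclass[2020]{60K35}

\maketitle

\section{Introduction}

In the activated random walk (ARW) model, each particle on a graph is either
\emph{active} or \emph{asleep}. An active particle jumps at rate one
according to a fixed kernel and, when alone at its vertex, falls asleep at
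rate $\lambda\in(0,\infty]$. It then waits until another particle lands on it
and wakes it. At time zero every particle is active. The system is
\emph{fixating} if each vertex is visited finitely often, and
\emph{nonfixating} if each vertex is visited infinitely often.

Which of the two occurs depends on the density $\mu$ of the initial
occupation. Nonfixation for $\mu>1$ was proved by \citet{She10} and by
\citet{AGG10}. \citet{RSZ19} showed that on $\Z^d$ there is a single critical
density $\mu_c$ such that every ergodic occupation is fixating when
$\mu<\mu_c$ and nonfixating when $\mu>\mu_c$. For simple random walk,
$\mu_c$ is positive \citep{RS12,ST17,ST18}, and it is less than one whenever
$\lambda<\infty$ \citep{Tag19,HRR23,Hu22,FG24,AFG24}. In one dimension
\citet{HJJ24} identified $\mu_c$ with the stationary density of the
driven-dissipative chain, and \citet{For25} gave a second proof. These
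results leave out the case $\mu=\mu_c$, where the system is conjectured to be
nonfixating; see \citet[Section 1.4]{Rol15}. A proof for iid occupations
appears in \citet{CRS14} in two cases where $\mu_c$ is explicit, namely
$\lambda=\infty$ and the totally asymmetric walk on $\Z$. For simple random
walk and finite $\lambda$, \citet{FHJ26} point out that the behavior at
$\mu_c$ is unknown, as is whether it depends on the initial law.

Here we prove the conjecture (Theorem \ref{thm:main} and Corollary
\ref{cor:main}). The proof covers simple random walk on any infinite
transitive graph, amenable or not and unimodular or not. It also covers walks
on $\Z^d$ with any bias and range, apart from the totally asymmetric case
just mentioned. The result is quantitative: for every ergodic occupation of
density $\mu\le\mu_c$,
\begin{equation}\label{eq:intro}
\PP[\text{a given vertex is never visited}]
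\le\frac{1+\lambda}{\lambda}\,(\mu_c-\mu).
\end{equation}
At $\mu=0$ this is the bound $\mu_c\ge\lambda/(1+\lambda)$ of \citet{RS12}
and \citet{ST18}. At $\mu=\mu_c$ it says that every vertex is visited, and a
local modification (Lemma \ref{lem:surgery}) then rules out fixation.

Our starting point is the lemma of \citet{She10} that bounds ARW from below
by multiple source internal aggregation (MSIA). We prove that MSIA also gives
a bound from above (Theorem \ref{thm:msia}). Stabilize an occupation, and
make each vertex that was not visited a trap with probability
$\lambda/(1+\lambda)$. Then adding particles to the occupation increases the
number of visits, in law, by no more than letting the new particles walk
until each finds a free trap. The new particles wake nobody in this
comparison, although in the true dynamics one of them can start an
arbitrarily large avalanche. Hence a system with a positive density of
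unvisited vertices can absorb a positive density of extra particles, and so
it is not critical.

Without traps, the comparison is the known observation that an extra particle
may be forced to walk to the sink; see \citet{LL24} and
\citet[Section 2.4]{For25}. The difficulty is that the traps depend on the
whole evolution of the other particles, so the walk cannot be performed in
advance. Lemma \ref{lem:step} computes the error that this dependence causes
in a single step, and finds that it has a sign. There we split the
stabilization according to the successive chances to sleep at one vertex, an
idea due to \citet{ST18}.

Section \ref{sec:comparison} proves the comparison and Section
\ref{sec:critical} treats the critical density. In Section
\ref{sec:monotone} we show that the number of particles left asleep in a
finite set is stochastically increasing in the kernel. Its stationary law is
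therefore superadditive on every graph. Both statements were posed as
questions in \citet[Section 2.5]{For25}. The appendix contains a conservation
lemma and checks our hypotheses on the kernel in the main examples.

\section{Notation and Comparison with Internal Aggregation}
\label{sec:comparison}

Let $S$ be a countable set of vertices and $P$ a transition kernel on $S$
with $P(x,x)=0$. The letter $V$ always denotes a finite subset of $S$ which
the $P$-walk leaves almost surely from every starting point. Set
\[
p=\frac{\lambda}{1+\lambda}\in(0,1],\qquad q=1-p,\qquad \N=\{0,1,2,\dots\}.
\]
An \emph{occupation} is a function $\eta:S\to\N$. We write
$|\eta|=\sum_x\eta(x)$, and $\delta_x$ for a single particle at $x$.
Functions on $S$ are ordered pointwise.

We use the construction of \citet{DF91} and \citet{RS12}, in a form that
covers ARW and MSIA together. Each vertex $x$ carries \emph{jumps}
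$J_{x,0},J_{x,1},\dots$ of law $P(x,\cdot)$, all independent. It also carries
\emph{thresholds} $\sigma_{x,0},\sigma_{x,1},\ldots\in\N$, and the family of
thresholds is independent of the jumps. Jumps and thresholds together are
called \emph{instructions}. Given $\eta$ and $u:S\to\N$, let
\[
n[u](x)=\eta(x)+\sum_{y\in S}\#\{k<u(y):J_{y,k}=x\}.
\]
If every $y$ has emitted $u(y)$ particles, then $n[u](x)$ is the number of
visits to $x$, initial particles included, and $n[u](x)-u(x)$ is the number
of particles at $x$. We say $u$ is \emph{stable} at $x$ if
\[
n[u](x)-u(x)\le\sigma_{x,u(x)}.
\]
The left side is allowed to be negative. To \emph{stabilize} $V$, start from
$u=0$ and, as long as some $x\in V$ is unstable, \emph{topple} such an $x$ by
raising $u(x)$ by one. Each toppling moves a particle by a fresh step of the
walk, and particles outside $V$ do not move. So the expected number of
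topplings is at most $\sum_{x\in V}\eta(x)$ times the largest mean exit time
from $V$.

The \emph{least action principle} says that if $v:S\to\N$ is stable on $V$,
then $u\le v$ throughout the procedure. Indeed, if $u\le v$ and $u(x)=v(x)$
for some $x\in V$, then $u$ is stable at $x$ and $x$ is not toppled. Thus the
final $u$, called the \emph{odometer}, is the least function that is stable
on $V$. It does not depend on the order of topplings, nor on whether some
particles are introduced late. It is nondecreasing in $V$ and $\eta$, and
nonincreasing in the thresholds.

We need two choices of thresholds.
\begin{itemize}
\item In \emph{ARW} they are iid Bernoulli$(p)$. In terms of the usual stacks
of sleep and jump instructions, $\sigma_{x,k}=1$ means that a sleep
instruction directly precedes $J_{x,k}$, so that a lone particle sleeps
instead of taking this jump. We write $u_V^\eta$ for the odometer and
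$n_V^\eta=n[u_V^\eta]$ for the visit counts.
\item In \emph{MSIA with capacities} $c:S\to\N$ we take $\sigma_{x,k}=c(x)$.
Each particle walks until it leaves $V$ or finds a vertex with unused
capacity. We write $m_V^{\eta,c}$ for the visit counts. A vertex $x\in V$
ends with $\min\{c(x),m_V^{\eta,c}(x)\}$ particles.
\end{itemize}
The MSIA of \citet{She10} has $c\equiv1$, and the lower bound proved there
corresponds to $m_V^{\eta,1}\le n_V^\eta$.

For the rest of this section fix $V$ and an occupation $\eta$ with
$|\eta|<\infty$, and put
\[
n=n_V^\eta,\qquad n^y=n_V^{\eta+\delta_y},\qquad
a_x(n)=p\,\one_{\{n(x)=0\}}.
\]
All of these are computed from the same instructions. If $y\notin V$ then
$n^y=n+\delta_y$. The letters $f$ and $F$ denote bounded nondecreasing
functions of a finitely supported occupation, with $f\ge0$.

\begin{lemma}\label{lem:step}
For every $x\in V$,
\begin{align*}
\E[f(n)F(n^x)]\le{}&\E[f(n)\,a_x(n)\,F(n+\delta_x)]\\
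&+\sum_yP(x,y)\,\E[f(n)\,(1-a_x(n))\,F(n^y+\delta_x)].
\end{align*}
\end{lemma}

\begin{proof}
We condition throughout on the instructions at all vertices other than $x$.
For a finite occupation $\beta$ with $\beta(x)=0$, let
\[
M(\beta)=n_{V\setminus\{x\}}^{\eta+\beta},\qquad
Q(\beta)=M(\beta)(x)-|\beta|.
\]
These functions are now deterministic. Since $M$ is nondecreasing,
\begin{equation}\label{eq:skipfree}
Q(\beta+\delta_y)\ge Q(\beta)-1.
\end{equation}
Write $\sigma_k=\sigma_{x,k}$ and $\beta_k=\sum_{i<k}\delta_{J_{x,i}}$, and
let $Y$ be an independent vertex of law $P(x,\cdot)$.

Stabilize $V$ by toppling $x$ only when the rest of $V$ is stable. Starting
from $\eta$, once $x$ has toppled $k$ times and the rest of $V$ is stable
again, the visit counts are $M(\beta_k)$ and $x$ holds $Q(\beta_k)$
particles. The same reasoning applies to $\eta+\delta_x$ and to
$\eta+\delta_Y$, and gives
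\begin{align*}
n&=M(\beta_\tau),
 &\tau&=\min\{k:Q(\beta_k)\le\sigma_k\},\\
n^x&=M(\beta_{\tau'})+\delta_x,
 &\tau'&=\min\{k:Q(\beta_k)+1\le\sigma_k\},\\
n^Y&=M(\beta_{\tau''}+\delta_Y),
 &\tau''&=\min\{k:Q(\beta_k+\delta_Y)+1\le\sigma_k\}.
\end{align*}
Clearly $\tau'\ge\tau$, and $\tau''\ge\tau$ by \eqref{eq:skipfree}.

The last two lines use one stopping rule from two starting points, so we
introduce its value function. Let $\Phi(\beta)=F(M(\beta)+\delta_x)$ and
\[
g(\beta)=\E[\Phi(\beta+\beta_{T})],\qquad
T=\min\{k:Q(\beta+\beta_k)+1\le\sigma_k\}.
\]
Here $T\le u_V^{\eta+\beta+\delta_x}(x)<\infty$ almost surely. Set
\[
\bar g(\beta)=\sum_yP(x,y)g(\beta+\delta_y),\qquad D=\bar g-\Phi.
\]
As $\Phi$ is nondecreasing, $D\ge0$. Conditioning on $\sigma_0$ and $J_{x,0}$
shows that
\begin{equation}\label{eq:value}
\begin{aligned}
g&=\bar g&&\text{where }Q\ge1,\\
g&=p\Phi+q\bar g=\bar g-pD=\Phi+qD&&\text{where }Q=0.
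\end{aligned}
\end{equation}

Suppose first that $Q(0)=0$. Then $\tau=0$, $n=M(0)$ and $a_x(n)=p$. By
\eqref{eq:value},
\[
\E[F(n^x)]=g(0)=pF(n+\delta_x)+q\,\E[F(n^Y+\delta_x)],
\]
so the claim holds with equality.

Now suppose that $Q(0)\ge1$. Then $a_x(n)=0$, and we must show
\[
\E[f(n)\Delta]\ge0,\qquad\text{where }\Delta=F(n^Y+\delta_x)-F(n^x).
\]
Let $\mathcal G$ be generated by $\tau$ and the instructions at $x$ with
index less than $\tau$. It determines $n$. By \eqref{eq:skipfree},
$Q(\beta_\tau)$ is $0$ or $1$.

If $Q(\beta_\tau)=0$, the stabilization of $\eta$ ended without consulting
$\sigma_\tau$, so all instructions from index $\tau$ on are fresh. Given
$\mathcal G$, the mean of $F(n^x)$ is $g(\beta_\tau)$ and the mean of
$F(n^Y+\delta_x)$ is $\bar g(\beta_\tau)$. Hence
\begin{equation}\label{eq:gain}
\E[\Delta\mid\mathcal G]=pD(\beta_\tau).
\end{equation}

If $Q(\beta_\tau)=1$, then $\sigma_\tau=1$, while $J_{x,\tau}$ and all later
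instructions are fresh. We have $\tau'>\tau$, so the conditional mean of
$F(n^x)$ is $\bar g(\beta_\tau)$. For the other term, condition also on
$Y=y$. If $Q(\beta_\tau+\delta_y)\ge1$, the value of $\sigma_\tau$ is
irrelevant and the mean of $F(n^Y+\delta_x)$ is $g(\beta_\tau+\delta_y)$. If
$Q(\beta_\tau+\delta_y)=0$, then $\tau''=\tau$ and
$F(n^Y+\delta_x)=\Phi(\beta_\tau+\delta_y)=(g-qD)(\beta_\tau+\delta_y)$.
Averaging over $y$, and using that $J_{x,\tau}$ has the law of $Y$, we get
\begin{equation}\label{eq:loss}
\E[\Delta\mid\mathcal G]
=-q\,\E\bigl[\one_{\{Q(\beta_{\tau+1})=0\}}D(\beta_{\tau+1})
\bigm|\mathcal G\bigr].
\end{equation}

To compare the gain \eqref{eq:gain} with the loss \eqref{eq:loss}, let
$\nu=\min\{k:Q(\beta_k)=0\}$. This is the odometer at $x$ when the thresholds
at $x$ are set to zero. So $1\le\nu<\infty$, and $\nu$ does not depend on
$(\sigma_k)$. Also $\tau\le\nu$, and $Q(\beta_{\nu-1})=1$ by
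\eqref{eq:skipfree}. The two formulas give
\begin{align*}
\E[f(n)\Delta]={}&p\,\E[f(M(\beta_\nu))D(\beta_\nu);\ \tau=\nu]\\
&-q\,\E[f(M(\beta_{\nu-1}))D(\beta_\nu);\ \tau=\nu-1].
\end{align*}
Given the jumps and the event $\{\tau\ge\nu-1\}$, the threshold
$\sigma_{\nu-1}$ is still Bernoulli$(p)$. If it equals one then
$\tau=\nu-1$, and otherwise $\tau=\nu$. Therefore
\[
\E[f(n)\Delta]=pq\,\E\bigl[\bigl(f(M(\beta_\nu))-f(M(\beta_{\nu-1}))\bigr)
D(\beta_\nu);\ \tau\ge\nu-1\bigr]\ge0.\qedhere
\]
\end{proof}

The weight $f(n)(1-a_x(n))$ on the right side of the lemma is again
nonnegative and nondecreasing. This allows us to iterate.

\begin{theorem}\label{thm:walk}
Let $X$ be a $P$-walk from $y$, independent of the instructions. Stop it when
it is outside $V$. In addition, each time it is at a vertex $x\in V$ with
$n(x)=0$, stop it with probability $p$, independently of everything else. Let
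$T$ be the time at which it stops and $\ell=\sum_{t=0}^{T}\delta_{X(t)}$.
Then
\[
\E[f(n)F(n^y)]\le\E[f(n)F(n+\ell)].
\]
\end{theorem}

\begin{proof}
Put $\ell_t=\sum_{s<t}\delta_{X(s)}$ and
\[
I_t=\E[f(n)F(n+\ell);\ T<t]+\E[f(n)F(n^{X(t)}+\ell_t);\ T\ge t].
\]
Then $I_0$ is the left side of the claim, and $I_t$ tends to the right side
because $T<\infty$. We show that $I_t\le I_{t+1}$.

Condition on $X(0),\dots,X(t)$ being $x_0,\dots,x_t$, with
$x_0,\dots,x_{t-1}\in V$. Given also the instructions, the event $\{T\ge t\}$
has probability
\[
w(n)=\prod_{s<t}(1-a_{x_s}(n)),
\]
which is nondecreasing in $n$. If $x_t\notin V$, then on this event $T=t$ and
$n^{x_t}+\ell_t=n+\ell$, so the event contributes equally to $I_t$ and
$I_{t+1}$. If $x_t\in V$, apply Lemma \ref{lem:step} at $x_t$ with $fw$ in
place of $f$ and $F(\,\cdot+\ell_t)$ in place of $F$. Its left side is the
contribution of $\{T\ge t\}$ to $I_t$. The two terms on its right side are
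the contributions of $\{T=t\}$ and $\{T\ge t+1\}$ to $I_{t+1}$.
\end{proof}

\begin{theorem}\label{thm:msia}
Let $\xi$ be a finite occupation. Let $(b_x)$ be iid Bernoulli$(p)$,
independent of the instructions, and set $c(x)=b_x\one_{\{n_V^\eta(x)=0\}}$.
Then $n_V^{\eta+\xi}$ is stochastically dominated by
\[
n_V^\eta+m_V^{\xi,c},
\]
where the MSIA uses an independent family of jumps.
\end{theorem}

\begin{proof}
Define a Markov kernel $K_y$ on finite occupations as follows. Given $h$, toss
fresh coins $(b_x)$ and run a $P$-walk from $y$ until it is outside $V$ or at
a vertex $x$ with $h(x)=0$ and $b_x=1$. Then add the visits of this walk to
$h$. For a fixed path and fixed coins, a larger $h$ stops the walk no
earlier. So $K_y$ preserves stochastic domination.

When $h=n$, this is the walk of Theorem \ref{thm:walk}, except that it may
stop at a vertex only on its first visit there. This can only make it longer.
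Taking $f=1$, we see that for every $\eta$ the law of $n_V^{\eta+\delta_y}$
is dominated by the result of applying $K_y$ to $n_V^\eta$. Write
$\xi=\delta_{y_1}+\dots+\delta_{y_j}$. By induction, $n_V^{\eta+\xi}$ is
dominated by the result of applying $K_{y_1},\dots,K_{y_j}$ in turn to
$n_V^\eta$.

A coin at $x$ matters only for the first of these $j$ walks to reach $x$, so
we may use the same coins for all of them. Each walk then stops on leaving
$V$ or at the first vertex with $c=1$ where no earlier walk has stopped. This
is MSIA with capacities $c$, with the particles released one at a time.
\end{proof}

\section{Nonfixation at the Critical Density}\label{sec:critical}

Fix a vertex $\oo$ of the infinite set $S$. A \emph{path} is a finite
sequence of vertices whose steps have positive probability under $P$. In this
section we assume:
\begin{enumerate}
\item[(A1)] A group $\Gamma$ of permutations of $S$ acts transitively and
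preserves $P$, and $\sum_xP(x,y)=1$ for all $y$.
\item[(A2)] The undirected edges $\{x,y\}$ with $P(x,y)>0$ connect $S$. For
all $x\ne y$, infinitely many vertices can be reached from $y$ by paths that
avoid $x$.
\end{enumerate}
These conditions hold for simple random walk on any infinite, connected,
locally finite transitive graph. They also hold, with $\Gamma$ the
translations, for any random walk on $\Z^d$ whose steps generate $\Z^d$ and
take at least two values. See Lemma \ref{lem:examples}.

Occupations are now random, independent of the ARW instructions, and have a
$\Gamma$-invariant law with finite \emph{density} $\mu=\E[\eta(\oo)]$.
Ergodicity refers to $\Gamma$. An invariant field that is independent from
vertex to vertex is weakly mixing. So an ergodic $\eta$ remains ergodic when
we adjoin the instructions or an independent iid field.

Let $u^\eta$, $n^\eta$ and $m^{\eta,c}$ be the increasing limits of the
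finite volume quantities as $V\uparrow S$. We call $\eta$ \emph{fixating} if
almost surely $n^\eta(x)<\infty$ for all $x$, and \emph{nonfixating} if almost
surely $n^\eta(x)=\infty$ for all $x$. This is the standard reformulation of
fixation for the continuous time process; see \citet[Lemma 4]{RS12},
\citet[Section 2.3]{Rol20} and \citet[Section 2]{ST18}. If $\eta$ is
fixating, then $u^\eta$ is finite and stable everywhere and
$n^\eta=n[u^\eta]$. Finally, let
\[
\theta(\eta)=\PP[n^\eta(\oo)=0].
\]

Lemma \ref{lem:conservation} in the appendix says that stabilization cannot
increase the density. We use it in two forms:
\begin{align}
\PP[n^\eta(\oo)-u^\eta(\oo)=1]&\le\E[\eta(\oo)]
&&\text{if $\eta$ is fixating},\label{eq:consARW}\\
\E[\min\{c(\oo),m^{\xi,c}(\oo)\}]&\le\E[\xi(\oo)]
&&\text{if $(\xi,c)$ is invariant}.\label{eq:consMSIA}
\end{align}
In the second, $(\xi,c)$ is independent of the jumps used by the MSIA.

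\begin{theorem}\label{thm:lipschitz}
If the pair of occupations $(\eta,\xi)$ has an invariant law, then
\[
\theta(\eta+\xi)\ge\theta(\eta)-\frac{\E[\xi(\oo)]}{p}.
\]
\end{theorem}

\begin{proof}
Let $c(x)=b_x\one_{\{n^\eta(x)=0\}}$ and $m=m^{\xi,c}$, using independent
coins and jumps. Take $V\ni\oo$, condition on $(\eta,\xi)$, and apply Theorem
\ref{thm:msia} to their restrictions to $V$. Since $n_V^\eta\le n^\eta$, the
capacities in that theorem are at least $c$ on $V$, so its MSIA visits $\oo$
at most $m(\oo)$ times. Hence
\[
\PP[n_V^{\eta+\xi}(\oo)=0]\ge\PP[n^\eta(\oo)=0,\ m(\oo)=0].
\]
Letting $V\uparrow S$ gives
\[
\theta(\eta+\xi)\ge\theta(\eta)-\PP[n^\eta(\oo)=0,\ m(\oo)\ge1].
\]
The capacity of $\oo$ plays no role until a particle is there, so the event
$\{m(\oo)\ge1\}$ does not depend on $b_\oo$. Thus
\[
p\,\PP[n^\eta(\oo)=0,\ m(\oo)\ge1]=\E[\min\{c(\oo),m(\oo)\}],
\]
which is at most $\E[\xi(\oo)]$ by \eqref{eq:consMSIA}.
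\end{proof}

Next we relate $\theta$ to fixation.

\begin{lemma}\label{lem:dichotomy}
Let $\eta$ be ergodic, and let $A\subset S$ be a $\Gamma$-equivariant
function of $\eta$ and the instructions. Suppose that almost surely no path
leads out of $A$. Then $A=\emptyset$ almost surely or $A=S$ almost surely. In
particular, $\eta$ is either fixating or nonfixating.
\end{lemma}

\begin{proof}
If $P(x,y)>0$, then $\{x\in A\}\subset\{y\in A\}$ up to a null set. The two
events have the same probability, so they coincide almost surely. By
connectedness $A\in\{\emptyset,S\}$, and ergodicity gives the first claim.
For the second take $A=\{x:n^\eta(x)=\infty\}$. A vertex $x\in A$ uses all
its jumps, and infinitely many of them go to each $y$ with $P(x,y)>0$.
\end{proof}

So $\theta(\eta)>0$ implies fixation. For the converse we need one more piece
of notation. Let $B_j(w)$ be the set of vertices that can be reached from $w$
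in at most $j$ steps, each of probability at least $1/j$. Let
$B_j^*(x)=\{w:x\in B_j(w)\}$. Since the rows and columns of $P$ sum to one,
these sets are finite.

\begin{lemma}\label{lem:surgery}
Let $\eta$ be ergodic and fixating. If its density $\mu$ is less than one, or
if it is iid with $\PP[\eta(\oo)=0]>0$, then $\theta(\eta)>0$.
\end{lemma}

\begin{proof}
We will divert the particles that jump to $\oo$ into a set $H$ where there is
room for them. Write $u=u^\eta$. If $\mu<1$, let
$H=\{x:n^\eta(x)=u(x)\}$ be the set of vertices that end up empty. If
$\mu\ge1$, so that $\eta$ is iid, let $H=\{x:\eta(x)\ge1\}$. In both cases
$\PP[\eta(\oo)=0]>0$ and $\PP[\oo\in H]>0$, where we use \eqref{eq:consARW}
when $\mu<1$.

We claim that almost surely, from each $y\ne\oo$, infinitely many vertices of
$H$ can be reached by paths avoiding $\oo$. By Lemma \ref{lem:dichotomy}, the
set of vertices from which no path reaches $H$ is almost surely empty. So
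$\alpha_j=\PP[B_j(w)\cap H\ne\emptyset]$, which does not depend on $w$, tends
to one. Fix a finite set $K\ni\oo$. Only finitely many $w$ have
$B_j(w)\cap K\ne\emptyset$. By (A2), some other $w$ can be reached from $y$
while avoiding $\oo$. Hence, with probability at least $\alpha_j$, a path
avoiding $\oo$ leads from $y$ to $H\setminus K$. As $j$ and $K$ are
arbitrary, the claim follows.

Work on the event that $\eta(\oo)=0$, that $n^\eta$ is finite and that the
claim holds. For each $x$, call $J_{x,0},\dots,J_{x,u(x)-1}$ the \emph{list}
of $x$. Exactly $k=n^\eta(\oo)$ entries of the lists equal $\oo$. Let
$y_1,\dots,y_k$ be the vertices whose lists contain them, with repetitions.
Choose distinct $z_1,\dots,z_k\in H$ and paths from $y_i$ to $z_i$ that avoid
$\oo$. Edit the lists as follows: empty the list of $\oo$, delete all entries
equal to $\oo$, and for each step $x\to x'$ of each chosen path append $x'$ to
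the list of $x$. Let $v(x)$ be the length of the new list of $x$.

Let $W$ be the finite set consisting of $\oo$ and the vertices on the chosen
paths. For $x\in W$, overwrite the first $v(x)$ jumps at $x$ with the new
list, and set $\sigma_{x,v(x)}=1$. If $\mu\ge1$, also set $\eta(z_i)=0$ for
all $i$.

Compare $v$ in the new data with $u$ in the old data. The vertex $\oo$ now has
no visits and no particles. Replacing the jump $y_i\to\oo$ by the $i$th path
adds one particle at $z_i$, and leaves the number of particles unchanged at
every other vertex of $S\setminus\{\oo\}$. Emptying the list of $\oo$ only
lowers these numbers. Each $z_i$ either was empty or has lost an initial
particle. So every vertex of $W$ holds at most one particle, and no vertex
outside $W$ holds more than before. Thus $v$ is stable everywhere. By the
least action principle, $n^\eta(\oo)=0$ for the new data.

The modification assigns prescribed values to finitely many coordinates, and
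there are countably many such assignments. So one fixed assignment produces
$n^\eta(\oo)=0$ with positive probability. The coordinates it overwrites are
independent of the rest, and they take the prescribed values with positive
probability. Hence $\theta(\eta)>0$.
\end{proof}

Define $\mu_c$ as the supremum of the densities of fixating ergodic
occupations. Part (i) below shows that this is the usual critical density.
That part is due to \citet{RSZ19} on $\Z^d$, and we adapt their two-stage
argument to our setting.

\begin{theorem}\label{thm:main}
Assume (A1) and (A2), and let $\lambda\in(0,\infty]$. Then $p\le\mu_c\le1$,
and the following hold for every ergodic occupation $\eta$ of density $\mu$.
\begin{enumerate}
\item[(i)] If $\mu<\mu_c$ then $\eta$ is fixating, and if $\mu>\mu_c$ it is
nonfixating.
\item[(ii)] If $\mu\le\mu_c$ then $\theta(\eta)\le(\mu_c-\mu)/p$.
\item[(iii)] If $\mu=\mu_c$ then $\eta$ is nonfixating, provided that
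$\mu_c<1$ or that $\eta$ is iid and nonconstant.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) The second statement follows from the definition and Lemma
\ref{lem:dichotomy}. Suppose $\mu<\mu_c$. Take a fixating ergodic $\eta'$ of
density $\mu'>\mu$, independent of $\eta$, and let $m=m^{\eta,\eta'}$. If
$m(\oo)$ were almost surely infinite, \eqref{eq:consMSIA} would give
$\mu'\le\mu$. So there are $\epsilon>0$ and $r<\infty$ with
\[
\PP[m(\oo)\le r]\ge2\epsilon,\qquad\PP[n^{\eta'}(\oo)>r]\le\epsilon.
\]
Run this MSIA in $V\ni\oo$ with the jumps of the ARW, and let $v$ be its
odometer. It leaves at most $\eta'(x)$ particles at each $x\in V$. Given
$(\eta,\eta')$, the ARW instructions $(J_{x,v(x)+k},\sigma_{x,v(x)+k})_{x,k}$
are unread and have the original law. Let $u'$ and $n'$ be the odometer and
visit counts obtained by stabilizing $\eta'$ in $V$ with these instructions.
Then $v+u'$ is stable on $V$ for the ARW started from $\eta$. By the least
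action principle, $n_V^\eta(\oo)\le m(\oo)+n'(\oo)$, and so
$\PP[n_V^\eta(\oo)\le2r]\ge\epsilon$. Let $V\uparrow S$ and apply Lemma
\ref{lem:dichotomy}.

We next check that $\mu_c\le1$. For an arbitrary kernel with
$\sum_xP_x[\text{hit }\oo]=\infty$, \citet[Theorem 2.3 and the first part of
the proof of Theorem 3.1]{She10} shows that an iid Poisson occupation of mean
greater than one makes infinitely many visits to $\oo$, already in MSIA with
capacities one. Our sum is infinite. If $\oo$ is recurrent, each of the
infinitely many vertices reachable from it contributes one. If $\oo$ is
transient, the sum is $\sum_t\sum_xP^t(x,\oo)\big/\sum_tP^t(\oo,\oo)$, which
is infinite by (A1). So $\mu_c\le1$ by (i).

(ii) We may assume $\theta(\eta)>0$. Let $0<\epsilon<p\,\theta(\eta)$, and
let $\xi$ be an independent iid Poisson occupation of mean $\epsilon$. Then
$\eta+\xi$ is ergodic, and $\theta(\eta+\xi)>0$ by Theorem
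\ref{thm:lipschitz}. By Lemma \ref{lem:dichotomy} it is fixating, so
$\mu+\epsilon\le\mu_c$. Now let $\epsilon\uparrow p\,\theta(\eta)$. The
choice $\eta=0$ gives $\mu_c\ge p$.

(iii) A nonconstant iid occupation of density at most one has
$\PP[\eta(\oo)=0]>0$. So in either case, fixation would imply
$\theta(\eta)>0$ by Lemma \ref{lem:surgery}. But $\theta(\eta)=0$ by (ii).
Hence $\eta$ is nonfixating by Lemma \ref{lem:dichotomy}.
\end{proof}

\begin{corollary}\label{cor:main}
Consider simple random walk on an infinite, connected, locally finite
transitive graph, with $\lambda\in(0,\infty]$.
\begin{enumerate}
\item[(a)] A nonconstant iid occupation of density $\mu$ is fixating if and
only if $\mu<\mu_c$.
\item[(b)] If $\lambda<\infty$ and the graph is $\Z^d$, $d\ge1$, or is
transient, the same holds for every ergodic occupation.
\item[(c)] For iid Poisson occupations $\eta_\mu$, the function
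$\mu\mapsto\theta(\eta_\mu)$ is Lipschitz on $[0,\infty)$ with constant
$1/p$, and it is positive exactly on $[0,\mu_c)$. The number of visits to
$\oo$ tends to infinity in probability as $\mu\uparrow\mu_c$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (a) is contained in Theorem \ref{thm:main}. For (b) we need only that
$\mu_c<1$ when $\lambda<\infty$. This was proved by \citet{HRR23} for $\Z$,
by \citet{AFG24} for $\Z^2$, and by \citet{Tag19} for transient transitive
graphs. The first statement of (c) follows from Theorem \ref{thm:lipschitz},
Lemma \ref{lem:surgery} and (a). For the second, let
$\mu\mapsto\eta_\mu(x)$ be independent Poisson processes. On any finite $V$,
almost surely $\eta_\mu=\eta_{\mu_c}$ for $\mu$ close to $\mu_c$. So
$n^{\eta_\mu}(\oo)$ increases to $n^{\eta_{\mu_c}}(\oo)=\infty$.
\end{proof}

\begin{remark}
Some proviso is needed in Theorem \ref{thm:main}(iii), since for
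$\lambda=\infty$ the occupation $\eta\equiv1$ is critical and never moves.
The factor $1/p$ in (ii) is the best one that is valid on all lattices.
Indeed $\theta(0)=1$, and $\mu_c(\Z^d)\to p$ as $d\to\infty$ by
\citet{JKM25}.
\end{remark}

\section{Monotonicity of the Number of Sleeping Particles}
\label{sec:monotone}

We return to the setting of Section \ref{sec:comparison}, with no symmetry
assumption. For a deterministic occupation $\eta$ supported on $V$, let
\[
N=|\eta|-\sum_{x\notin V}n_V^\eta(x)
\]
be the number of particles left asleep in $V$. Its law depends on $P$ only
through the entries in $V\times V$. One expects that sending a particle out
of $V$ lowers $N$. This is false for fixed instructions, since the particle
might otherwise have driven out several others. The weight $f$ in Theorem
\ref{thm:walk} shows that it is true in law.

\begin{theorem}\label{thm:monotone}
Let $P'$ be a kernel with $P'(x,y)\le P(x,y)$ for all $x,y\in V$. For every
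$\eta$ supported on $V$, the law of $N$ under $P'$ is stochastically
dominated by its law under $P$.
\end{theorem}

\begin{proof}
It is enough to lower a single entry $P(z,y)$ with $z,y\in V$. Add a new
vertex $\partial\notin V$. For $t\in[0,1]$, let $P_t$ be the kernel in which
each jump from $z$ to $y$ is redirected to $\partial$ with probability $t$.
Let $\varphi:\Z\to[0,1]$ be nondecreasing, and let $h(t)$ be the mean of
$\varphi(N)$ under $P_t$. We must show that $h(t)\le h(0)$.

Take instructions for $P_t$. Let $N$ and $N^y$ be the numbers of sleeping
particles obtained from $\eta$ and $\eta+\delta_y$, and let $R\subset R'$ be
the sets of redirected jumps used in these two stabilizations. Then
$|R|=n(\partial)$, and $|R'|\le r$ where $r=|\eta|+1$.

Now restore each redirected jump independently with probability $\epsilon$.
This gives instructions for $P_{(1-\epsilon)t}$. Let $\tilde N$ be the number
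of sleeping particles they leave from $\eta$. If no jump of $R$ is restored,
then $\tilde N=N$. If exactly one jump of $R'$ is restored and it lies in
$R$, then $\tilde N=N^y$, because using this jump has the same effect in $V$
as using the redirected one and then adding a particle at $y$. Given the
original instructions, this second event has probability
$\epsilon|R|(1-\epsilon)^{|R'|-1}$, which is within $\epsilon^2r^2$ of
$\epsilon|R|$. In all remaining cases at least two jumps of $R'$ are
restored, which has probability at most $\epsilon^2r^2$. Therefore
\begin{equation}\label{eq:russo}
h((1-\epsilon)t)-h(t)\ge
\epsilon\,\E\bigl[n(\partial)(\varphi(N^y)-\varphi(N))\bigr]-2\epsilon^2r^2.
\end{equation}

Apply Theorem \ref{thm:walk} to $P_t$ with
\[
f(n)=\min\{n(\partial),r\},\qquad
F(n)=-\varphi\Bigl(r-\sum_{x\notin V}n(x)\Bigr).
\]
We have $F(n^y)=-\varphi(N^y)$. Since $\ell$ has at most one visit outside
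$V$, we also have $F(n+\ell)\le-\varphi(N)$. So the expectation in
\eqref{eq:russo} is nonnegative, for every $t$.

Fix $s\in(0,1)$ and use \eqref{eq:russo} $j$ times with $1-\epsilon=s^{1/j}$.
As $j\epsilon^2\to0$, this gives $h(st)\ge h(t)$. Finally $h(st)\to h(0)$ as
$s\to0$, because the stabilization under $P_0$ uses finitely many jumps.
\end{proof}

The \emph{driven-dissipative chain} on $V$ adds an active particle at a
uniform vertex, stabilizes $V$, and discards the particles that leave. Its
stationary law is that of the stabilization of one active particle per vertex
\citep{LL24}. Let $N_V$ denote the number of sleeping particles under this
law.

\begin{corollary}\label{cor:superadditive}
If $V$ is the disjoint union of $V_1$ and $V_2$, then $N_V$ stochastically
dominates the sum of independent copies of $N_{V_1}$ and $N_{V_2}$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:monotone} with $\eta=\one_V$, where $P'$ sends every
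jump between $V_1$ and $V_2$ out of $V$. Under $P'$ the two parts evolve
independently.
\end{proof}

For nearest neighbor walks on $\Z$ and two intervals separated by one extra
vertex, superadditivity is Proposition 1 of \citet{For25}.

\section{Further Remarks and Questions}

\begin{enumerate}
\item The proof of Lemma \ref{lem:step} uses the sleep rate only at the
vertex $x$. So Sections \ref{sec:comparison} and \ref{sec:monotone} remain
valid when $\lambda$ varies from vertex to vertex, with $p$ replaced by its
local value.
\item For Poisson occupations on $\Z^d$, is $\theta(\eta_\mu)$ also bounded
below by a constant multiple of $\mu_c-\mu$? Together with \eqref{eq:intro},
this would give a critical exponent equal to one in every dimension.
\item Corollary \ref{cor:main} shows that the number of visits to $\oo$
diverges as $\mu\uparrow\mu_c$. Is the divergence logarithmic in
$1/(\mu_c-\mu)$ on trees and in high dimensions?
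\item The cancellation between \eqref{eq:gain} and \eqref{eq:loss} needs the
thresholds at a vertex to be independent. In the stochastic sandpile they
alternate between two values. Is there a substitute for Theorem
\ref{thm:msia} in that model?
\end{enumerate}
Other conjectures on the critical state are collected in \citet{DRS10},
\citet{Rol20} and \citet{LS24}.

\section{Appendix}

We first prove the lemma behind \eqref{eq:consARW} and \eqref{eq:consMSIA}.
Since $S$ need not be amenable or unimodular, we weight the vertices by a
Green's function, as is done in \citet{She10} and \citet{Tag19}.

\begin{lemma}\label{lem:conservation}
Assume (A1) and (A2). Let an occupation $\eta$ of density $\mu<\infty$ and a
family of thresholds have an invariant joint law and be independent of the
jumps. Let $\zeta_V(x)$ be the number of particles at $x$ after stabilizing
$V$. Suppose that almost surely $\zeta_V(\oo)$ takes the same value $\zeta$
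for all $V$ containing some random finite set. Then $\E[\zeta]\le\mu$.
\end{lemma}

For a fixating ARW the hypothesis holds with $\zeta=n^\eta(\oo)-u^\eta(\oo)$.
For MSIA it always holds, with $\zeta=\min\{c(\oo),m^{\eta,c}(\oo)\}$.

\begin{proof}
The sets $B_j^*(x)$ increase to the set $B^*(x)$ of vertices from which a
path leads to $x$. No particle enters $B^*(x)$ from outside, so $\zeta_V(x)$
depends on $V$ only through $V\cap B^*(x)$. Put
\[
Z_j(x)=\min\{\zeta_V(x):V\supset B_j^*(x)\}.
\]
It follows that $Z_j(\oo)\uparrow\zeta$. By invariance,
$\kappa_j=\E[Z_j(x)]$ does not depend on $x$, and it is at most
$\mu|B_j^*(x)|<\infty$. It is enough to show that $\kappa_j\le\mu$.

Fix $V\ni\oo$, and let $e(x)$ be the mean odometer at $x$. It is finite on
$V$ and zero elsewhere. Each jump is fresh when it is used, so the mean
number of jumps from $y$ to $x$ is $e(y)P(y,x)$. Hence
\begin{equation}\label{eq:balance}
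e(x)-\sum_yP(y,x)e(y)=\mu-\E[\zeta_V(x)],\qquad x\in V.
\end{equation}
By (A1), $\hat P(x,y)=P(y,x)$ is a transition kernel. The $\hat P$-walk
leaves $V$ almost surely, since a finite set closed under $\hat P$ would also
be closed under $P$, contrary to (A2). Let $G(x)$ be the mean number of visits
to $x$ by the $\hat P$-walk from $\oo$ before it leaves $V$. Then
\eqref{eq:balance} gives
\begin{equation}\label{eq:green}
0\le e(\oo)=\sum_{x\in V}G(x)\bigl(\mu-\E[\zeta_V(x)]\bigr).
\end{equation}

Let $L=\{x\in V:B_j^*(x)\not\subset V\}$. From any vertex of $L$, the
$\hat P$-walk leaves $V$ within $j$ steps with probability at least $j^{-j}$.
So $\sum_{x\in L}G(x)\le j^{j+1}$. For $x\in V\setminus L$ we have
$\E[\zeta_V(x)]\ge\kappa_j$. Inserting this in \eqref{eq:green} gives
\[
(\kappa_j-\mu)\sum_{x\in V}G(x)\le\kappa_j\,j^{j+1}.
\]
The sum is the mean exit time from $V$, which tends to infinity as
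$V\uparrow S$. Thus $\kappa_j\le\mu$.
\end{proof}

\begin{lemma}\label{lem:examples}
Conditions (A1) and (A2) hold for simple random walk on an infinite,
connected, locally finite transitive graph. They also hold for a random walk
on $\Z^d$ whose steps are nonzero, generate $\Z^d$, and take at least two
values.
\end{lemma}

\begin{proof}
Only the second part of (A2) needs an argument.

On a transitive graph, suppose that $S\setminus\{x\}$ has a finite component
$C$, and take $w\in C$. By transitivity, $S\setminus\{w\}$ has a component of
size $|C|$. The set $S\setminus C$ is infinite, connected and avoids $w$. So
this component lies in $C\setminus\{w\}$, which is too small.

On $\Z^d$, order the vertices by an injective homomorphism to $\mathbb R$.
Reversing the order if necessary, there are possible steps $a$ and $b$ with
$a>\oo$ and $a>b$. Suppose that the set $C$ of vertices reachable from some
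$y\ne\oo$ while avoiding $\oo$ is finite. Both $C+a$ and $C+b$ lie in
$C\cup\{\oo\}$, so $\max C+a=\oo$. If $b>\oo$, then $\max C<\max C+b<\oo$. If
$b<\oo$, then $\min C+b<\min C<\oo$. In either case $C+b$ has a point outside
$C\cup\{\oo\}$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem[Amir and Gurel-Gurevich(2010)]{AGG10}
G.~Amir and O.~Gurel-Gurevich. On fixation of activated random walks.
\emph{Electron. Commun. Probab.} \textbf{15}, 119--123 (2010).

\bibitem[Asselah et~al.(2024)]{AFG24}
A.~Asselah, N.~Forien and A.~Gaudilli\`ere. The critical density for activated
random walks is always less than 1. \emph{Ann. Probab.} \textbf{52} (2024).
arXiv:2210.04779.

\bibitem[Cabezas et~al.(2014)]{CRS14}
M.~Cabezas, L.~T. Rolla and V.~Sidoravicius. Non-equilibrium phase
transitions: activated random walks at criticality. \emph{J. Stat. Phys.}
\textbf{155}, 1112--1125 (2014).

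\bibitem[Diaconis and Fulton(1991)]{DF91}
P.~Diaconis and W.~Fulton. A growth model, a game, an algebra, Lagrange
inversion, and characteristic classes. \emph{Rend. Sem. Mat. Univ. Politec.
Torino} \textbf{49}, 95--119 (1991).

\bibitem[Dickman et~al.(2010)]{DRS10}
R.~Dickman, L.~T. Rolla and V.~Sidoravicius. Activated random walkers: facts,
conjectures and challenges. \emph{J. Stat. Phys.} \textbf{138}, 126--142
(2010).

\bibitem[Forien(2025)]{For25}
N.~Forien. A new proof of superadditivity and of the density conjecture for
activated random walks on the line. arXiv:2502.02579 (2025).

\bibitem[Forien and Gaudilli\`ere(2024)]{FG24}
N.~Forien and A.~Gaudilli\`ere. Active phase for activated random walks on the
lattice in all dimensions. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}
\textbf{60} (2024). arXiv:2203.02476.

\bibitem[Forien et~al.(2026)]{FHJ26}
N.~Forien, C.~Hoffman, T.~Johnson, J.~Meisel, J.~Richey and L.~T. Rolla.
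Explosivity in 1-d activated random walk. \emph{Electron. Commun. Probab.}
\textbf{31}, paper 66 (2026).

\bibitem[Hoffman et~al.(2024)]{HJJ24}
C.~Hoffman, T.~Johnson and M.~Junge. The density conjecture for activated
random walk. arXiv:2406.01731 (2024).

\bibitem[Hoffman et~al.(2023)]{HRR23}
C.~Hoffman, J.~Richey and L.~T. Rolla. Active phase for activated random walk
on $\Z$. \emph{Comm. Math. Phys.} \textbf{399}, 717--735 (2023).

\bibitem[Hu(2022)]{Hu22}
Y.~Hu. Active phase for activated random walk on $\Z^2$. Preprint (2022).

\bibitem[Junge et~al.(2025)]{JKM25}
M.~Junge, H.~Kaufman and J.~Meisel. Mean-field limit for activated random walk
on the integer lattice. arXiv:2509.10616 (2025).

\bibitem[Levine and Liang(2024)]{LL24}
L.~Levine and F.~Liang. Exact sampling and fast mixing of activated random
walk. \emph{Electron. J. Probab.} \textbf{29}, 1--20 (2024).

\bibitem[Levine and Silvestri(2024)]{LS24}
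L.~Levine and V.~Silvestri. Universality conjectures for activated random
walk. \emph{Probab. Surv.} \textbf{21}, 1--27 (2024).

\bibitem[Rolla(2015)]{Rol15}
L.~T. Rolla. Activated random walks. Lecture notes, arXiv:1507.04341 (2015).

\bibitem[Rolla(2020)]{Rol20}
L.~T. Rolla. Activated random walks on $\Z^d$. \emph{Probab. Surv.}
\textbf{17}, 478--544 (2020).

\bibitem[Rolla and Sidoravicius(2012)]{RS12}
L.~T. Rolla and V.~Sidoravicius. Absorbing-state phase transition for
driven-dissipative stochastic dynamics on $\Z$. \emph{Invent. Math.}
\textbf{188}, 127--150 (2012).

\bibitem[Rolla et~al.(2019)]{RSZ19}
L.~T. Rolla, V.~Sidoravicius and O.~Zindy. Universality and sharpness in
activated random walks. \emph{Ann. Henri Poincar\'e} \textbf{20}, 1823--1835
(2019).

\bibitem[Shellef(2010)]{She10}
E.~Shellef. Nonfixation for activated random walks. \emph{ALEA Lat. Am. J.
Probab. Math. Stat.} \textbf{7}, 137--149 (2010).

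\bibitem[Sidoravicius and Teixeira(2017)]{ST17}
V.~Sidoravicius and A.~Teixeira. Absorbing-state transition for stochastic
sandpiles and activated random walks. \emph{Electron. J. Probab.} \textbf{22}
(2017). arXiv:1412.7098.

\bibitem[Stauffer and Taggi(2018)]{ST18}
A.~Stauffer and L.~Taggi. Critical density of activated random walks on
transitive graphs. \emph{Ann. Probab.} \textbf{46}, 2190--2220 (2018).

\bibitem[Taggi(2019)]{Tag19}
L.~Taggi. Active phase for activated random walks on $\Z^d$, $d\ge3$, with
density less than one and arbitrary sleeping rate. \emph{Ann. Inst. Henri
Poincar\'e Probab. Stat.} \textbf{55}, 1751--1764 (2019).

\end{thebibliography}

\end{document}
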